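\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bM{\mathbb{M}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\osc{\operatorname{osc}}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\ep{\varepsilon}

\begin{document}

\title[Non-local Bellman equations]{Sobolev regularity theory for non-local Bellman equations with general stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

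\begin{abstract}
We consider the Bellman equation
$$
\sup_{\mu\in\cA}L_\mu u=f,\quad x\in D\,;\quad u|_{D^c}=0,
$$
where the $L_\mu$ are symmetric $\alpha$-stable operators and $\alpha\in(0,2)$. The family is only assumed to be uniformly bounded and non-degenerate, so its L\'evy measures may be singular. We prove the Calder\'on--Zygmund estimate for all large $p$, which is the non-local counterpart of Caffarelli's $W^{2,p}$ theorem, and an Evans--Krylov estimate. On bounded $C^1$ open sets we then obtain unique solvability in Sobolev spaces weighted by powers of the distance to the boundary. The lower limit of the admissible powers is sharp.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the fully nonlinear problem
\begin{equation}\label{eq}
\begin{cases}
F[u](x):=\sup_{\mu\in\cA}L_\mu u(x)=f(x),\quad &x\in D,\\
u(x)=0,&x\in D^c,
\end{cases}
\end{equation}
where $D\subset\bR^d$, $d\geq2$, is a bounded $C^1$ open set. For $\alpha\in(0,2)$ and an even measure $\mu$ on the unit sphere $\bS$,
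$$
L_\mu u:=\int_{\bS}A_eu\,\mu(de),\qquad
A_eu(x):=c_\alpha\int_0^\infty\frac{u(x+re)+u(x-re)-2u(x)}{r^{1+\alpha}}\,dr,
$$
and $c_\alpha$ is chosen so that $A_e$ has symbol $-|e\cdot\xi|^\alpha$. The set $\cA$ is an arbitrary non-empty subset of the class $\cK$ of even measures satisfying
\begin{equation}\label{nondeg}
\mu(\bS)\leq\Lambda,\qquad \int_{\bS}|e\cdot\xi|^\alpha\mu(de)\geq\Lambda^{-1}|\xi|^\alpha\quad\forall\xi\in\bR^d.
\end{equation}
Equation \eqref{eq} arises when one controls the directions and intensities of the jumps of a stable process killed upon leaving $D$. The measures in $\cA$ may be atomic and mutually singular. For example, $F[u]$ can be the supremum of $\sum_iA_{e_i}u$ over all orthonormal bases $(e_i)$.

For $F=\Delta^{\alpha/2}$ and $C^{1,1}$ sets, Choi, Kim and Ryu \cite{CKR} proved that
\begin{equation}\label{intro1}
\int_D\big(|\rho^{-\alpha/2}u|^p+|\rho^{\alpha/2}\Delta^{\alpha/2}u|^p\big)\rho^{\theta-d}dx\leq C\int_D|\rho^{\alpha/2}f|^p\rho^{\theta-d}dx
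\end{equation}
for $p>1$ and $\theta\in(d-1,d-1+p)$, where $\rho(x):=\operatorname{dist}(x,D^c)$. Their proof relies on heat kernel bounds and on the $L_p$ theory in $\bR^d$. For \eqref{eq} there is no heat kernel, and the $L_p$ theory in $\bR^d$ is itself the main difficulty. Our main result is the estimate
\begin{equation}\label{intro2}
\|\Delta^{\alpha/2}u\|_{L_p(\bR^d)}\leq C\|F[u]\|_{L_p(\bR^d)},\qquad p>p_0(d,\alpha,\Lambda).
\end{equation}
From it we derive \eqref{intro1} for the nonlinear problem when $d-1<\theta<\alpha p/2$.

We turn to earlier work, beginning with linear equations. H\"older estimates for general stable operators are due to Ros-Oton and Serra \cite{RSgen,RSC1}. Dong and Ryu \cite{DR} extended the weighted theory of \cite{CKR} to these operators. See \cite{CFR,MY} for the fractional Laplacian on Lipschitz domains, and \cite{DJK} for $L_p$ estimates with $x$-dependent kernels.

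For nonlinear equations, the non-local Evans--Krylov theorem was proved by Caffarelli and Silvestre \cite{CS11} for smooth kernels and by Serra \cite{Ser} for rough ones. Boundary regularity is treated in \cite{RSduke}. All three papers need kernels comparable to $|y|^{-d-\alpha}$.

Much less is known in Sobolev spaces. The second order $W^{2,p}$ theorem of Caffarelli \cite{Caf} rests on the Aleksandrov--Bakelman--Pucci (ABP) estimate. The non-local ABP estimate of \cite{CS09} involves the supremum of $f$, and a counterexample to integral versions is given in \cite{JX}. For the finite dimensional family of kernels $y^TAy\,|y|^{-d-\alpha-2}$, Guillen and Schwab \cite{GS} obtained an ABP estimate and Yu \cite{Yu} a $W^{\alpha,\ep}$ estimate. Kitano \cite{Kit} proved $W^{\alpha,p}$ estimates for this family, using the fact that a Riesz potential of $u$ solves a second order equation. This is the closest result to \eqref{intro2} that we know, and \cite{Kit} describes the question for other kernels as largely open. See also \cite{ZMZ} for potential estimates for Isaacs equations.

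Our results compare with these as follows.
\begin{itemize}
\item We prove \eqref{intro2} and its interior version for every family $\cA\subset\cK$ (Theorem \ref{thmCZ}). To our knowledge this is new even for two operators with smooth positive spectral densities.
\item We prove the Evans--Krylov estimate with no pointwise upper or lower bound on the kernels (Theorem \ref{thmEK}).
\item We solve \eqref{eq} uniquely in weighted Sobolev spaces on $C^1$ open sets, down to the sharp endpoint $\theta=d-1$ (Theorem \ref{thmD}).
\end{itemize}

The central step is Proposition \ref{key}, an estimate for the mean oscillation of $\Delta^{\alpha/2}u$. With singular kernels, one-sided bounds on the quantities $A_eu$ do not give two-sided ones, so the usual proof of the Evans--Krylov theorem is not available. We show instead that any blow-up limit solves one \emph{linear} equation supporting $F$. Convexity then turns weak convergence into strong convergence. No $W^{\alpha,\ep}$ estimate is needed.

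Several ideas come from elsewhere. The use of sharp functions for Bellman equations follows Krylov's approach (see \cite{DKL}), and the blow-up follows \cite{Ser}. That averages of translates of a solution satisfy a differential inequality is the basis of \cite{CS11}. The existence proof is in the spirit of Safonov \cite{Saf}. As a tool we need an ABP estimate for $\cK$, and we include a proof since we know no published one. It works with adjoint solutions as in \cite{FS}, and uses stopping times and freezing in ways reminiscent of \cite{KKPT} and \cite{DPR}. For recent ABP estimates for kinetic equations see \cite{HZ,L6}.

Section \ref{sec2} states the results. Section \ref{sec3} bounds the solution itself, and Section \ref{sec4} bounds its derivatives of order $\alpha$. The theorems are proved in Section \ref{sec5}. Linear estimates and barriers are collected in the Appendix.

We close with notation. We write $\jb{x}:=(1+|x|^2)^{1/2}$ and $r':=r/(r-1)$. The Bessel potential space on $\bR^d$ is $H^\alpha_p$, and $[\cdot]_\gamma$ is the $C^\gamma(\bR^d)$ seminorm. For a ball $B$, $RB$ is its concentric dilate and $y_B$ is the average of $y$ over $B$. Constants $C,c>0$ depend only on $d,\alpha,\Lambda$, the exponents involved and, where it appears, $D$. They never depend on $\cA$.

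\section{Main results}\label{sec2}

\subsection{Setting}
The class $\cK$ is convex and weakly compact. Enlarging $\Lambda$, we assume that $\Delta^{\alpha/2}=L_\sigma$ with $\sigma\in\cK$. For an even function $W\in C(\bS)$ put $\mu(W):=\int W d\mu$ and
$$
F(W):=\sup_{\mu\in\cA}\mu(W),\qquad M^+(W):=\sup_{\mu\in\cK}\mu(W),\qquad M^-(W):=\inf_{\mu\in\cK}\mu(W).
$$
Then $F$ is convex and positively homogeneous, and
\begin{equation}\label{ell}
M^-(W-W')\leq F(W)-F(W')\leq M^+(W-W').
\end{equation}
Let $Au(x)$ be the function $e\mapsto A_eu(x)$. Thus $F[u]=F(Au)$, and we set $M^\pm[u]:=M^\pm(Au)$.

Throughout, we fix
$$
\kappa:=\frac\alpha4,\qquad \frac\alpha2<\beta_0<\beta_1<1\wedge\alpha,\qquad r_0>\max\Big\{\frac{4d}{\kappa},\frac{d}{d-\alpha},\frac{d}{(1\wedge\alpha)-\beta_1}\Big\}.
$$
Then $\beta_0>\alpha-1$, and $H^\alpha_r\subset C^{\beta_1}$ for $r\geq r_0$. Let $X$ be the space of even functions in the Slobodeckij space $W^{\kappa/2}_{r_0}(\bS)$. It is reflexive and compactly embedded in $C(\bS)$. By Lemma \ref{lin}, $A$ extends to a bounded map from $H^\alpha_r$ to $L_r(\bR^d;X)$ for $r\geq r_0$. Tails are measured by
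$$
\|u\|_*:=\sup_x\jb{x}^{-\alpha/2}|u(x)|,\qquad \|u\|_{*,\gamma}:=\sup_x\jb{x}^{-\alpha/2}\|u\|_{C^\gamma(B_1(x))}.
$$
For an open set $O$, let $\cH_r(O)$ consist of all $u\in C(\bR^d)\cap H^\alpha_{r,loc}(O)$ with $\|u\|_*<\infty$. For such $u$ we define $Au\in L_{r,loc}(O;C(\bS))$ locally as $A(\chi u)+A((1-\chi)u)$, with a cut-off $\chi\in C_c^\infty(O)$. Finally, we fix $\zeta\in C_c^\infty(B_{3/4})$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_{1/2}$.

\subsection{Regularity of solutions}

\begin{theorem}[Calder\'on--Zygmund estimate]\label{thmCZ}
There is $p_0=p_0(d,\alpha,\Lambda)<\infty$ such that the following holds for $p\in(p_0,\infty)$.
\begin{enumerate}[(i)]
\item If $u\in H^\alpha_p$, then $\|\Delta^{\alpha/2}u\|_{L_p}\leq C\|F[u]\|_{L_p}$.
\item If $u\in\cH_p(B_1)$, then
$$
\|\zeta u\|_{H^\alpha_p}+\big\|\sup_e|A_eu|\big\|_{L_p(B_{1/2})}\leq C\big(\|F[u]\|_{L_p(B_1)}+\|u\|_*\big).
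$$
\end{enumerate}
\end{theorem}

\begin{theorem}[Evans--Krylov estimate]\label{thmEK}
There is $\gamma_0=\gamma_0(d,\alpha,\Lambda)>0$ such that, for $\gamma\in(0,\gamma_0]$ and $u\in C^{\alpha+\gamma}_{loc}(B_1)$ with $\|u\|_{*,\gamma}<\infty$,
$$
\|u\|_{C^{\alpha+\gamma}(B_{1/2})}\leq C\big(\|F[u]\|_{C^\gamma(B_1)}+\|u\|_{*,\gamma}\big).
$$
\end{theorem}

A global H\"older norm on the right is needed already for linear singular operators \cite{RSgen}.

\subsection{Uniqueness and existence}
Let $L_{p,\theta}(D):=L_p(D,\rho^{\theta-d}dx)$. For $x\in D$ put $u_x(y):=u(x+\rho(x)y/2)$, and define
$$
\|u\|^p_{H^\alpha_{p,\theta}(D)}:=\int_D\|\zeta u_x\|_{H^\alpha_p}^p\,\rho(x)^{\theta-d}dx.
$$
By the localization property of $H^\alpha_p$, this norm is equivalent to the one used in \cite{CKR}.

\begin{theorem}\label{thmD}
Let $D$ be a bounded $C^1$ open set, $p\in(p_0,\infty)$ and
$$
d-1<\theta<\alpha p/2 .
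$$
For every $f\in L_{p,\theta+\alpha p/2}(D)$ there is a unique $u\in\cH_p(D)$ which vanishes on $D^c$ and satisfies $F[u]=f$ a.e.\ in $D$. Moreover,
\begin{equation}\label{main}
\|u\|_{H^\alpha_{p,\theta-\alpha p/2}(D)}+\big\|\sup_e|A_eu|\big\|_{L_{p,\theta+\alpha p/2}(D)}+\sup_D\rho^{\frac\theta p-\frac\alpha2}|u|\leq C\|f\|_{L_{p,\theta+\alpha p/2}(D)}.
\end{equation}
If $f\in C^\gamma(\overline D)$ with $0<\gamma\leq\gamma_0$, then $u\in C^{\alpha+\gamma}_{loc}(D)$ and the equation holds everywhere in $D$.
\end{theorem}

\begin{remark}
$(i)$ The condition $\theta>d-1$ is necessary, already for $\Delta^{\alpha/2}$ in a ball \cite[Remark 2.5]{CKR}. We do not claim that $p_0$ or the bound $\theta<\alpha p/2$ is optimal. For the kernels treated in \cite{Kit}, that paper gives a more precise range of $p$.

$(ii)$ If $\sup_{\mu\in\cA}(L_\mu u+f_\mu(x))=0$, then $|F[u]|\leq\sup_\mu|f_\mu|$. So the $L_p$ estimates cover running costs that depend on the control. For $x$-dependent operators see Remark \ref{bmo}.

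$(iii)$ We treat neither parabolic equations nor kernels that are not homogeneous.
\end{remark}

\section{The zero-th order estimates}\label{sec3}

In this section and the next, $b(x):=(1-|x|^2)_+^N$ is the function of Lemma \ref{bump}. We use the product rule $A_e(vw)=vA_ew+wA_ev+\Gamma_e(v,w)$, where
$$
\Gamma_e(v,w)(x):=c_\alpha\int_\bR\big(v(x+re)-v(x)\big)\big(w(x+re)-w(x)\big)\frac{dr}{|r|^{1+\alpha}}.
$$

\subsection{A maximum principle}

\begin{lemma}\label{adj}
There is $\eta_0=\eta_0(d,\alpha,\Lambda)>0$ with the following property. Let $x\mapsto\mu_x\in\cK$ be measurable and $L\phi(x):=L_{\mu_x}\phi(x)$. Let $0\leq g\in L_1\cap L_\infty$ satisfy $\|g\|_{L_1}\leq1$ and
\begin{equation}\label{super}
\int(L\phi-\phi)g\,dx\leq0\qquad\text{for all }0\leq\phi\in C_c^\infty.
\end{equation}
Then $\|g\|_{L_{1+\eta_0}}\leq C$.
\end{lemma}

\begin{proof}
Put $r=r_0$, $g(E):=\int_Eg$ and $\mu_E:=g(E)^{-1}\int_E\mu_xg\,dx\in\cK$. By mollification, \eqref{super} holds for all nonnegative $\phi\in H^\alpha_r$ with compact support.

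\textbf{1}. Let $Q$ be a cube with center $x_0$ and side $l$, where $R:=\sqrt d\,l\leq1$. Take $\phi=b((\cdot-x_0)/R)$. By Lemma \ref{bump}, $L\phi-\phi\geq R^{-\alpha}\phi$ outside $B_{l/8}(x_0)$, and $L\phi-\phi\geq-CR^{-\alpha}$ inside. Since $\phi\geq(3/4)^N$ on $Q$, \eqref{super} gives
\begin{equation}\label{doub}
g(Q)\leq Cg(B_{l/8}(x_0)).
\end{equation}

\textbf{2}. Let $|\cdot|$ denote the norm of the Hilbert space $H^{-d}_2(\bS)$. On the compact set $\cK$, both $|\cdot|$ and $\|\cdot\|_{X^*}$ induce the weak topology. Hence for every $\eta>0$,
\begin{equation}\label{two}
\|\mu-\mu'\|_{X^*}^{r'}\leq\eta+C_\eta|\mu-\mu'|^2,\qquad\mu,\mu'\in\cK.
\end{equation}
For $M>2^d$ and $k\geq1$, let $\cS_k$ be the family of maximal dyadic cubes with $g(Q)>M^k|Q|$. They satisfy $g(Q)\leq2^dM^k|Q|$ and $|Q|<1/M$. Given $Q\in\cS_k$, let $Q'$ run over the cubes of $\cS_{k+1}$ inside $Q$, and put $Q^\flat:=Q\setminus\bigcup Q'$. We claim that for suitable $M$ and $c$,
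\begin{equation}\label{claim}
g(Q^\flat)+\sum_{Q'}g(Q')|\mu_{Q'}-\mu_Q|^2\geq c\,g(Q).
\end{equation}

We rescale so that $Q$ is a unit cube and $g(Q)=1$. This preserves \eqref{super}, and now
$$
2^{-d}M\leq g(Q')/|Q'|\leq2^dM,\qquad g\leq M\ \text{ a.e.\ on }Q^\flat.
$$
By \eqref{doub} there is a fixed cut-off $0\leq\chi\leq1$, supported in the interior of $Q$, with $\int\chi g\geq c_0$. For $K\geq4$, let $E$ be the union of the $K$-fold dilates of the balls circumscribed about the cubes $Q'$. Then $|E|\leq CK^d/M$, and we take $M$ so large that this is at most $1$.

Let $P_t$ be the semigroup of $L_{\mu_Q}$ and $u:=\int_0^\infty P_t1_E\,dt\geq0$. We have $\|P_t1_E\|_{L_r}\leq|E|^{1/r}\wedge Ct^{-d/(\alpha r')}|E|$ and $d>\alpha r'$. Applying Lemma \ref{lin}$(i)$ to truncations of the integral, we find that $u\in H^\alpha_r$, $-L_{\mu_Q}u=1_E$, and
$$
\ep:=\|u\|_{C^{\beta_0}}\leq C(K^d/M)^{1/r},\qquad \|Au\|_{L_r(\bR^d;X)}^r\leq CK^d/M.
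$$
We use $\phi=\chi(\ep-u)\geq0$ in \eqref{super}. Outside $Q$ we have $L\phi\geq0$. In $Q$, the product rule and $\beta_0>\alpha-1$ give $L\phi\geq-\chi Lu-C\ep$. Since $-Lu=1_E-(\mu_x-\mu_Q)(Au)$, we obtain
\begin{equation}\label{test}
c_0-g(Q^\flat)\leq\int\chi1_Eg\,dx\leq C\ep+\int_Q\chi\,(\mu_x-\mu_Q)(Au)\,g\,dx.
\end{equation}
By H\"older's inequality, $Q^\flat$ contributes at most $CK^{d/r}g(Q^\flat)^{1/r'}$ to the last integral.

Let $V_{Q'}$ be the Lebesgue average of $Au$ over $Q'$. On $Q'$ we have $\|Au-V_{Q'}\|_X\leq CK^{-\kappa/4}$ by Lemma \ref{lin}$(iii)$, and $\chi$ oscillates by at most $CM^{-1/d}$. So $Q'$ contributes at most
$$
g(Q')\Big(CK^{-\kappa/4}+\|V_{Q'}\|_X\big(CM^{-1/d}+\|\mu_{Q'}-\mu_Q\|_{X^*}\big)\Big).
$$
By Jensen's inequality, $\sum g(Q')\|V_{Q'}\|_X^r\leq2^dM\|Au\|^r_{L_r(\bR^d;X)}\leq CK^d$. Thus \eqref{test} yields
\begin{align*}
c_0\leq{}&g(Q^\flat)+CK^{-\kappa/4}+CK^{d/r}\big(M^{-1/r}+M^{-1/d}\big)\\
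&+CK^{d/r}\Big(g(Q^\flat)+\sum_{Q'}g(Q')\|\mu_{Q'}-\mu_Q\|_{X^*}^{r'}\Big)^{1/r'}.
\end{align*}
We fix $K$ and then $M$ so that the second and third terms add up to at most $c_0/2$. Now \eqref{two} with a small $\eta$ gives \eqref{claim}.

\textbf{3}. Put $h_0:=1+\max_\cK|\mu|^2$ and $I_k:=\sum_{Q\in\cS_k}g(Q)(h_0-|\mu_Q|^2)$. The measure $\mu_Q$ is the $g$-weighted mean of $\mu_{Q^\flat}$ and the $\mu_{Q'}$. By the variance identity,
$$
g(Q)(h_0-|\mu_Q|^2)-\sum_{Q'}g(Q')(h_0-|\mu_{Q'}|^2)
$$
is at least the left-hand side of \eqref{claim}. Hence $I_{k+1}\leq(1-c/h_0)I_k$. Since $g(\{g>M^k\})\leq I_k$ and $I_1\leq h_0$, the lemma follows.
\end{proof}

We put $r_1:=\max\{r_0,1+1/\eta_0\}$.

\begin{lemma}\label{abp}
Let $r\geq r_1$. If $\Omega:=\{v>0\}$ is bounded and $v\in\cH_r(\Omega)$, then
$$
\sup v\leq C|\Omega|^{\frac\alpha d-\frac1r}\big\|(M^+[v])^-\big\|_{L_r(\Omega)}.
$$
\end{lemma}

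\begin{proof}
By H\"older's inequality we may assume $r=r_1$. We first show that
\begin{equation}\label{res}
\sup w\leq C\lambda^{\frac{d}{\alpha r}-1}\big\|(\lambda w-M^+[w])^+\big\|_{L_r},\qquad w\in C_c^\infty,\ \lambda>0.
\end{equation}
By scaling, let $\lambda=1$. Given $\eta>0$, a partition of unity provides a weakly continuous map $x\mapsto\mu_x\in\cK$ with $Lw\geq M^+[w]-\eta e^{-|x|}$. Fix $x_0$. Evaluating at a maximum point shows that $\phi(x_0)\leq\sup(\phi-L\phi)^+$ for all $\phi\in C_c^\infty$. By the Hahn--Banach theorem in $C_0(\bR^d)$, there is a measure $g\geq0$ of mass at most $1$ with $\int(\phi-L\phi)\,dg=\phi(x_0)$ for all such $\phi$.

For a mollifier $\varrho$, the function $\varrho*g$ and the coefficients $(\varrho*(\mu g))/(\varrho*g)\in\cK$ satisfy the assumptions of Lemma \ref{adj}. Hence $\|g\|_{L_{r'}}\leq C$. Taking $\phi=w$ and letting $\eta\to0$ gives \eqref{res}.

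Now take a smooth convex $\Phi$ with $\Phi=0$ on $(-\infty,\eta]$, $0\leq\Phi'\leq1$ and $\Phi(t)\geq t-2\eta$. Let $v^\ep$ be a mollification of $v$. For small $\ep$, $w:=\Phi(v^\ep)$ is supported in a fixed compact subset of $\Omega$, on which $Av^\ep\to Av$ in $L_r$. By convexity, $M^+[w]\geq\Phi'(v^\ep)M^+[v^\ep]$. We use \eqref{res} with $\lambda$ such that $C\lambda^{d/(\alpha r)}|\Omega|^{1/r}=1/2$, and absorb the term $\lambda w$. It remains to let $\ep\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Weighted estimates}
Let $p\geq r_1$ and $0<s<\beta<\alpha/2$. For a function $f$ on $D$, define
$$
a(y):=\rho(y)^{\alpha-\frac dp}\|f\|_{L_p(B_{\rho(y)/2}(y))},\qquad N_f(x):=\sup_{y\in D}\frac{a(y)}{\rho(y)^s(\rho(x)+|x-y|)^{\beta-s}}.
$$

\begin{lemma}\label{zero}
$(i)$ If $u\in\cH_p(D)$ vanishes on $D^c$ and $M^+[u]\geq-|f|$ a.e.\ in $D$, then
$$
u(y)\leq CN_f(x)(\rho(x)+|x-y|)^\beta,\qquad x\in D,\ y\in\bR^d.
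$$
$(ii)$ If $d-1<\theta<\alpha p/2$, then $s$ and $\beta$ can be chosen so that
$$
\sup_D\rho^{\frac\theta p-\frac\alpha2+\beta}N_f+\|\rho^\beta N_f\|_{L_{p,\theta-\alpha p/2}(D)}\leq C\|f\|_{L_{p,\theta+\alpha p/2}(D)}.
$$
\end{lemma}

\begin{proof}
$(i)$ Fix $x$, and put $\omega(y):=(\rho(x)^2+|x-y|^2)^{(\beta-s)/2}$. Then $[\omega]_{\beta-s}\leq C$. Since $\rho(y)\leq\rho(x)+|x-y|$, we also have $|D^k\omega|\leq C\rho^{\beta-s-k}$ in $D$ for $k=1,2$. Take $\Psi_s$ and $\Psi_\beta$ from Lemma \ref{bar}. Splitting the integrals at $|r|=\rho/2$ gives
$$
\Psi_s|A_e\omega|+|\Gamma_e(\Psi_s,\omega)|\leq C\rho^{\beta-\alpha}\quad\text{in }D.
$$
So for a large $C_1$ independent of $x$, the function $W:=C_1\Psi_\beta+\Psi_s\omega$ satisfies
$$
M^+[W]\leq-c\rho^{-\alpha}W,\qquad W\approx\rho^s\omega\quad\text{in }D.
$$

Let $\eta>0$, and suppose that $K:=\sup u/(W+\eta)>0$. The supremum is attained at some $y_0\in D$. With $R:=\rho(y_0)/4$, put
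$$
v:=u-K(W+\eta)+c_1KW(y_0)\,b((\cdot-y_0)/R).
$$
Then $\{v>0\}\subset B_R(y_0)$, and $M^+[v]\geq-|f|$ in this ball if $c_1$ is small. Lemma \ref{abp} gives $c_1KW(y_0)=v(y_0)\leq Ca(y_0)$. Thus $K\leq CN_f(x)$, and we let $\eta\to0$.

$(ii)$ Put $s_0:=\alpha/2-\theta/p$. The assumption on $\theta$ allows us to take $0<s<s_0$ and $s_0+(d-1)/p<\beta<\alpha/2$. Both $\rho$ and $\omega$ are comparable to constants on each ball $B_{\rho(y)/2}(y)$. Therefore
$$
N_f(x)^p\leq C\int_D|f(y)|^p\rho(y)^{\theta-d+\alpha p/2}\frac{\rho(y)^{(s_0-s)p}}{(\rho(x)+|x-y|)^{(\beta-s)p}}\,dy.
$$
The fraction is at most $\rho(x)^{(s_0-\beta)p}$, which gives the first bound. For the second it suffices to show that
$$
\int_D\frac{\rho(x)^{(\beta-s_0)p-d}}{(\rho(x)+|x-y|)^{(\beta-s)p}}\,dx\leq C\rho(y)^{(s-s_0)p}.
$$
Since $(\beta-s_0)p-d>-1$, the set where $\rho(x)+|x-y|\in[R,2R)$ contributes at most $CR^{(s-s_0)p}$. We sum over $R=2^j\rho(y)$, $j\geq0$.
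\end{proof}

\section{Higher order estimates}\label{sec4}

For a real or $X$-valued function $y$, put
$$
\osc_r(y;B):=\Big(\frac1{|B|}\int_B\|y-y_B\|^rdx\Big)^{1/r},\qquad \cO_r(y;B):=\sum_{j\geq0}2^{-j\kappa/4}\osc_r(y;2^jB).
$$
We have $\|y-y_{B_1}\|_{L_r(2^jB_1)}\leq C2^{jd/r}\sum_{i\leq j}\osc_r(y;2^iB_1)$. Hence, for $r\geq r_0$,
\begin{equation}\label{tail}
\big\|\jb{x}^{-\kappa/2}(y-y_{B_1})\big\|_{L_r}\leq C\cO_r(y;B_1).
\end{equation}
From now on, $q:=2r_1$.

\begin{prop}\label{key}
For every $\ep>0$ there are $\delta\in(0,1)$ and $C_\ep$, depending only on $d,\alpha,\Lambda,\ep$, with the following property. Let $u\in\bigcap_{1<r<\infty}H^\alpha_r$ and $w:=\Delta^{\alpha/2}u$, and let $m\in C(\bS)$ be even. Then for every ball $B$,
\begin{equation}\label{keyeq}
\osc_1(w;B)\leq\ep\sup_{R\geq1}R^{-\delta}\osc_q(w;RB)+C_\ep\osc_q\big(F(Au+m);\delta^{-1}B\big).
\end{equation}
\end{prop}

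\begin{proof}
Suppose that \eqref{keyeq} fails with $\delta=1/n$ and $C_\ep=n^d$ for every $n$. After translating, dilating and normalizing, we have operators $F_n$, functions $u_n$ and $m_n$, and constants $c_n$ such that
\begin{gather}
\osc_q(w_n;B_R)\leq R^{1/n}\quad\forall R\geq1,\qquad \osc_1(w_n;B_1)>\ep,\label{contra}\\
F_n(Au_n+m_n)-c_n\to0\quad\text{in }L_{q,loc}.\notag
\end{gather}
Below, $n$ is large and we pass to subsequences freely.

\textbf{1}. \emph{The limit.} Put $V_n:=Au_n-(Au_n)_{B_1}$. By Lemma \ref{lin}$(ii)$,
\begin{equation}\label{Vn}
\osc_q(V_n;B_R)\leq CR^{1/n},\qquad R\geq1.
\end{equation}
By \eqref{tail}, $V_n$ converges weakly in $L_q(\bR^d,\jb{x}^{-\kappa q/2}dx;X)$ to some $V$. This limit satisfies $\osc_q(V;B_R)\leq C$ for $R\geq1$. Thus
$$
\cO(R):=\cO_q(V;B_R)\leq C,\qquad R\geq1.
$$

The functions $G_n(W):=F_n(W+(Au_n)_{B_1}+m_n)-c_n$ are convex and satisfy \eqref{ell}, and $G_n(V_n)\to0$ in $L_{q,loc}$. In particular $G_n(0)$ is bounded. So $G_n$ converges, uniformly on compact sets of even functions in $C(\bS)$, to a convex $G$ satisfying \eqref{ell}. Bounded subsets of $X$ are precompact in $C(\bS)$. Therefore $G(V_n)\to0$ locally in measure, and since $G(V_n)$ is bounded in $L_{q,loc}$,
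\begin{equation}\label{GVn}
G(V_n)\to0\quad\text{in }L_{r_1,loc}.
\end{equation}
By convexity, $G(V)\leq0$ a.e. By \eqref{ell} and the separation theorem, every subgradient of $G$ belongs to $\cK$.

We also record that, for $\mu\in\cK$ and $R\geq1$,
\begin{equation}\label{limlin}
\osc_q(V;B_R)\leq C\cO_q(\mu(V);B_R).
\end{equation}
To see this, apply Lemma \ref{lin}$(ii)$ to $\varrho*u_n$, where $\varrho$ is a compactly supported mollifier. Then $\mu(\varrho*V_n)$ converges locally uniformly, and the series is dominated by means of \eqref{Vn}. We let $n\to\infty$ and then remove the mollifier.

\textbf{2}. \emph{A comparison inequality.} Fix $\mu\in\cK$ and $t>0$. Let $P_s$ be the semigroup of $L_\mu$, with density $p_s$, and put
$$
\pi_t:=\frac1t\int_0^tp_s\,ds,\qquad Z_n:=\pi_t*\mu(V_n),\qquad Z:=\pi_t*\mu(V).
$$
By Lemma \ref{ker} and scaling, $\|\jb{x}^{\kappa/2}p_s\|_{L_{q'}}\leq C(t)s^{-d/(\alpha q)}$ for $s\leq t$. So both $\jb{x}^{\kappa/2}p_t$ and $\jb{x}^{\kappa/2}\pi_t$ belong to $L_{q'}$. It follows that $|Z_n|\leq C(t)\jb{x}^{\kappa/2}$, and that $Z_n\to Z$ and $P_tV_n\to P_tV$ locally uniformly, the latter with values in $C(\bS)$.

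Up to a constant, $Z_n=(P_tu_n-u_n)/t$. Hence $AZ_n=(P_tV_n-V_n)/t$, and \eqref{ell} gives
$$
M^-[Z_n]\leq h_n:=\frac{G(P_tV_n)-G(V_n)}{t}.
$$
By \eqref{GVn}, $h_n\to h:=G(P_tV)/t$ in $L_{r_1,loc}$. By Jensen's inequality, $h\leq0$.

Let $\phi=\phi_0-K\jb{x}^\kappa+K'$, where $\phi_0\in C_c^2$, $K>0$ and $K'\in\bR$, and put $\Omega:=\{\phi>Z\}$. For $\eta>0$ and large $n$, the set $\{\phi-\eta>Z_n\}$ lies in the bounded set $\Omega$. Also $M^+[\phi-Z_n]\geq M^-[\phi]-h_n$. We apply Lemma \ref{abp} to $\phi-\eta-Z_n$ and pass to the limit:
\begin{equation}\label{comp}
\sup(\phi-Z)\leq C|\Omega|^{\frac\alpha d-\frac1{r_1}}\big\|(h-M^-[\phi])^+\big\|_{L_{r_1}(\Omega)}.
\end{equation}

\textbf{3}. \emph{Approximate linear equations.} We claim that for each $R\geq1$ there is an affine function $\ell_R\leq G$, with linear part in $\cK$, such that
\begin{equation}\label{aff}
-C\cO(R)\leq\ell_R(V)\leq0\quad\text{a.e.\ in }B_R.
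\end{equation}
Step 2 applies equally to $R^{-\alpha}u_n(R\,\cdot)$, so we may assume $R=1$. Let $\bar V:=V_{B_1}$, let $\mu$ be a subgradient of $G$ at $\bar V$, and put
$$
y:=\mu(V-\bar V),\qquad \ell_1(W):=G(\bar V)+\mu(W-\bar V).
$$
Then $\ell_1(V)=G(\bar V)+y\leq G(V)\leq0$. Take any $H>\|\jb{x}^{-\kappa/2}(V-\bar V)\|_{L_q}$. By \eqref{tail}, it suffices to prove that $y\geq-CH$ a.e.\ in $B_1$ and that $G(\bar V)\geq-CH$. Note that $Z=\mu(\bar V)+\pi_t*y$, and that $A_e\jb{x}^\kappa$ is bounded uniformly in $e$.

For $t\leq1$, Minkowski's inequality gives $\|\jb{x}^{-\kappa/2}\pi_t*y\|_{L_q}\leq CH$. Take $\phi=\mu(\bar V)-H\jb{x}^\kappa$. Then $|\Omega|\leq C$ by Chebyshev's inequality, and $h-M^-[\phi]\leq CH$. So \eqref{comp} yields $\pi_t*y\geq-CH$ in $B_1$. Letting $t\to0$ proves the first bound.

For the second bound, suppose that $\tau:=-G(\bar V)>0$, and take $t=1$. By H\"older's inequality,
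$$
|\pi_1*y|\leq C_1H\jb{x}^\kappa\ \text{ in }\bR^d,\qquad h\leq-\tau+CH\ \text{ in }B_1.
$$
Take $\phi=\mu(\bar V)+c_1\tau b-C_1H\jb{x}^\kappa$, where $c_1>0$ is such that $c_1|M^-[b]|\leq1$. Then $\Omega\subset B_1$, and $h-M^-[\phi]\leq CH$ there. Evaluating \eqref{comp} at the origin gives $c_1\tau\leq CH$. This proves \eqref{aff}.

The numbers $\ell_R(0)$ are bounded, as one sees by averaging \eqref{aff} over $B_1$. Letting $R\to\infty$ along a subsequence, we find an affine $\ell\leq G$, with linear part $\mu\in\cK$, such that
\begin{equation}\label{aff2}
-C\limsup_{R\to\infty}\cO(R)\leq\ell(V)\leq0\quad\text{a.e.\ in }\bR^d.
\end{equation}

\textbf{4}. \emph{The oscillation vanishes at infinity.} For this $\mu$, the function $y:=\mu(V)$ is bounded by \eqref{aff2}. Fix $t>0$ and put $Y:=\pi_t*y-\inf\pi_t*y$. Inequality \eqref{comp}, with $h$ replaced by $0$, holds for every positive multiple of $Y$.

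Let $Q$ be a cube with center $x_0$ and side $l$, and put $\phi_0:=b((\cdot-x_0)/(4\sqrt d\,l))$. By Lemma \ref{bump}, $M^-[\phi_0]\geq-Cl^{-\alpha}1_Q$. We use \eqref{comp} with $\phi=\phi_0-K\jb{x}^\kappa$, and note that $\Omega\subset\{\phi_0>0\}\cap\{Y\leq1\}$. As $K\to0$ we get
$$
\sup(\phi_0-Y)\leq C\big(|Q\cap\{Y\leq1\}|/|Q|\big)^{1/r_1}.
$$
On any cube of side $2l$ containing $Q$ we have $\phi_0\geq(3/4)^N$. So there are $\delta_0,c_0\in(0,1)$ such that $|Q\cap\{Y\leq1\}|\leq\delta_0|Q|$ implies $Y>c_0$ on any such cube. The same holds for positive multiples of $Y$. The Calder\'on--Zygmund covering lemma \cite[Lemma 4.2]{CC} now shows, by induction on $k$, that
$$
|Q_0\cap\{Y>c_0^{-k}s\}|\leq(1-\delta_0)^k|Q_0|
$$
whenever $s>0$ and the cube $Q_0$ contains a point where $Y\leq s$. Since $Y$ is bounded and $\inf Y=0$, it follows that $Y_{B_R}\to0$ as $R\to\infty$.

Since $y$ is bounded, $(\pi_t*y-y)_{B_R}\to0$. Thus $y_{B_R}$ converges to a number $y_\infty$, and $y_\infty=\inf\pi_t*y$ for every $t$. Letting $t\to0$, we see that $y\geq y_\infty$ a.e. Hence $|y-y_\infty|_{B_R}\to0$, and so $\osc_q(y;B_R)\to0$. By \eqref{limlin} and dominated convergence, $\cO(R)\to0$. Now \eqref{aff2} shows that
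$$
\ell(V)=0\quad\text{a.e.\ in }\bR^d.
$$

\textbf{5}. \emph{Strong convergence.} The functions $G(V_n)-\ell(V_n)$ are nonnegative, and they tend weakly to $0$ in $L_{r_1,loc}$ by \eqref{GVn} and Step 4. So they tend to $0$ in $L_{1,loc}$. Hence $\ell(V_n)\to0$ in $L_{1,loc}$, and by interpolation in $L_{r_1,loc}$.

The function $\ell(V_n)$ differs from $L_\mu u_n$ by a constant. By \eqref{Vn} and dominated convergence, $\cO_{r_1}(L_\mu u_n;B_1)\to0$. Lemma \ref{lin}$(ii)$ then gives $\osc_{r_1}(Au_n;B_1)\to0$, which contradicts \eqref{contra}. The proposition is proved.
\end{proof}

\section{Proofs of Theorems \ref{thmCZ}, \ref{thmEK} and \ref{thmD}}\label{sec5}

We write $\cC u:=A(\zeta u)-\zeta Au$. By the homogeneity of $F$,
\begin{equation}\label{loc}
F\big(A(\zeta u)-\cC u\big)=\zeta F[u]\quad\text{in }\bR^d.
\end{equation}

\textbf{Proof of Theorem \ref{thmCZ}.} We take $p_0:=q$.

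$(i)$ By density and Lemma \ref{lin}$(i)$, we may assume $u\in C_c^\infty$. Let $\bM$ be the Hardy--Littlewood maximal operator and $\bM_qg:=(\bM|g|^q)^{1/q}$. By \eqref{keyeq} with $m=0$, the sharp function of $w=\Delta^{\alpha/2}u$ satisfies
$$
w^\#\leq C\ep\,\bM_qw+C_\ep\,\bM_qF[u].
$$
Since $p>q$, the Fefferman--Stein and Hardy--Littlewood theorems \cite{Ste} give
$$
\|w\|_{L_p}\leq C\ep\|w\|_{L_p}+C_\ep\|F[u]\|_{L_p}.
$$
We take $\ep$ small.

$(ii)$ Put $T:=\|F[u]\|_{L_p(B_1)}+\|u\|_*$. By $(i)$, \eqref{loc} and Lemmas \ref{lin} and \ref{com}, the left-hand side of the desired estimate is at most $C(T+\|u\|_{C^{\beta_0}(B_{7/8})})$. Since $H^\alpha_p\subset C^{\beta_1}$, so is $\|u\|_{C^{\beta_1}(B_{1/2})}$. We apply this to $u(x_0+R\,\cdot)$ for any ball $B_R(x_0)\Subset B_1$, and interpolate:
$$
R^{\beta_1}[u]_{C^{\beta_1}(B_{R/2}(x_0))}\leq\ep R^{\beta_1}[u]_{C^{\beta_1}(B_R(x_0))}+C_\ep T.
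$$
The standard absorption lemma \cite{Sim} and a covering give $\|u\|_{C^{\beta_1}(B_{7/8})}\leq CT$. This proves $(ii)$. \qed

\vspace{2mm}

\textbf{Proof of Theorem \ref{thmEK}.} For $w\in C^\gamma$, let $[w]'$ be the supremum of $r^{-\gamma}\osc_1(w;B)$ over all balls $B$, where $r$ is the radius of $B$. By the John--Nirenberg inequality, $\osc_q(w;B)\leq C_0r^\gamma[w]'$, and $C_0$ is independent of $\gamma\in(0,1)$. Let $\delta$ correspond to $\ep=1/(2C_0)$ in Proposition \ref{key}. We take $0<\gamma_0\leq\min\{\delta,\kappa,\beta_1-\beta_0\}$ so small that $(\alpha,\alpha+\gamma_0]$ contains no integer.

Let $w:=\Delta^{\alpha/2}(\zeta u)\in C^\gamma$. On a ball with center $x_0$, we apply \eqref{keyeq} to $\zeta u$ with $m=-\cC u(x_0)$. By \eqref{loc},
$$
\big|F(A(\zeta u)+m)-\zeta F[u]\big|(x)\leq\Lambda|x-x_0|^\gamma\sup_e[\cC_eu]_\gamma.
$$
Since $\gamma\leq\delta$, we obtain
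$$
[w]'\leq\tfrac12[w]'+C\big([\zeta F[u]]_\gamma+\sup_e[\cC_eu]_\gamma\big).
$$
Campanato's theorem, the Schauder estimate for $\Delta^{\alpha/2}$ and Lemma \ref{com} now give
$$
\|u\|_{C^{\alpha+\gamma}(B_{1/2})}\leq C\big(\|F[u]\|_{C^\gamma(B_1)}+\|u\|_{*,\gamma}+\|u\|_{C^{\beta_0+\gamma}(B_{7/8})}\big).
$$
The last term is removed by interpolation and absorption, as in the previous proof. \qed

\vspace{2mm}

\textbf{Proof of Theorem \ref{thmD}.}

\textbf{1}. A priori estimate and uniqueness.

Let $u\in\cH_p(D)$ solve \eqref{eq}. Then $M^+[\pm u]\geq-|f|$, and Lemma \ref{zero}$(i)$ gives $\|u_x\|_*\leq C\rho(x)^\beta N_f(x)$. Also $\|F[u_x]\|_{L_p(B_1)}\leq Ca(x)\leq C\rho(x)^\beta N_f(x)$. By Theorem \ref{thmCZ}$(ii)$,
\begin{equation}\label{scaled}
\|\zeta u_x\|_{H^\alpha_p}+\big\|\sup_e|A_e(u_x)|\big\|_{L_p(B_{1/2})}\leq C\rho(x)^\beta N_f(x).
\end{equation}
We integrate the $p$-th power against $\rho(x)^{\theta-d-\alpha p/2}dx$. Fubini's theorem and Lemma \ref{zero}$(ii)$ yield \eqref{main}.

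If $\tilde u$ is a solution with data $\tilde f$, then $M^+[\pm(u-\tilde u)]\geq-|f-\tilde f|$ by \eqref{ell}. So Lemma \ref{zero} gives
\begin{equation}\label{stab}
\sup|u-\tilde u|\leq C\|f-\tilde f\|_{L_{p,\theta+\alpha p/2}(D)}.
\end{equation}
This proves uniqueness.

\textbf{2}. Existence for H\"older data.

Let $0<\gamma\leq\gamma_0$. Define the spaces $\cE$ and $\cF$ by the norms
$$
\|u\|_\cE:=\sup_{x\in D}\rho(x)^{-\kappa}\|u_x\|_{C^{\alpha+\gamma}(B_{1/2})},\qquad \|f\|_\cF:=\sup_{x\in D}\rho(x)^{\alpha-\kappa}\|f_x\|_{C^\gamma(B_{1/2})},
$$
where functions in $\cE$ vanish on $D^c$. By covering, $B_{1/2}$ may be replaced with $B_1$. We have $\cE\subset C^\kappa(\bR^d)$. Any $u\in C^\kappa(\bR^d)$ vanishing on $D^c$ satisfies $\|u_x\|_{*,\gamma}\leq C\rho(x)^\kappa[u]_\kappa$. Lemma \ref{com} and the elementary bound $\|A_ev\|_{C^\gamma}\leq C\|v\|_{C^{\alpha+\gamma}}$ then give $\|F[u]\|_\cF\leq C\|u\|_\cE$.

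Conversely, let $u\in C(\bR^d)\cap C^{\alpha+\gamma}_{loc}(D)$ solve \eqref{eq} with $f\in\cF$. With $\beta=\kappa$ and $s=\kappa/2$, we have $N_f\leq C\|f\|_\cF$. So \eqref{scaled} gives $\|u_x\|_{C^{\beta_1}(B_{1/2})}\leq C\rho(x)^\kappa\|f\|_\cF$, and hence $[u]_\kappa\leq C\|f\|_\cF$. Theorem \ref{thmEK}, applied to each $u_x$, yields
\begin{equation}\label{hol}
\|u\|_\cE\leq C\|f\|_\cF.
\end{equation}

The operators $F_t:=(1-t)\Delta^{\alpha/2}+tF$, $t\in[0,1]$, correspond to the families $(1-t)\sigma+t\cA\subset\cK$. Thus \eqref{hol} holds for all of them with the same constant. They are injective on $\cE$ by Lemma \ref{zero}$(i)$. Closed balls of $\cE$ are compact in the uniform norm, and on such a ball uniform convergence implies locally uniform convergence of $Au$ in $D$.

The map $F_0:\cE\to\cF$ is onto. Indeed, for compactly supported $f\in\cF$ the classical solution exists \cite{FR}. For general $f$ we use cut-offs and \eqref{hol}. Suppose that $F_t$ is onto, and let $f\in\cF$. For $\tau>0$ smaller than a constant independent of $t$ and $f$, the map
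$$
u\mapsto F_t^{-1}\big(f-\tau(F[u]-\Delta^{\alpha/2}u)\big)
$$
sends a closed ball of $\cE$ into itself. It is continuous in the uniform norm, by compactness and the injectivity of $F_t$. By Schauder's theorem it has a fixed point, which solves $F_{t+\tau}[u]=f$. After finitely many steps we conclude that $F=F_1$ is onto. Since $C^\gamma(\overline D)\subset\cF$, this also proves the last assertion of the theorem.

\textbf{3}. Existence for general data.

Take $f_n\in C_c^\infty(D)$ converging to $f$ in $L_{p,\theta+\alpha p/2}(D)$, and let $u_n$ be the corresponding solutions. By \eqref{stab} and \eqref{main}, $u_n$ converges uniformly to some $u\in\cH_p(D)$ vanishing on $D^c$. It remains to show that $h:=f-F[u]$ vanishes.

Let $x_0\in D$ be an $L_p$-Lebesgue point of $h$ with $h_0:=h(x_0)>0$. For small $R$ put
$$
v:=u_n-u-\sup|u_n-u|+c_1h_0R^\alpha b((\cdot-x_0)/R),
$$
where $c_1|M^-[b]|\leq1$. Then $\{v>0\}\subset B_R(x_0)$, and $M^+[v]\geq(f_n-f)+(h-h_0)$ there by \eqref{ell}. We apply Lemma \ref{abp} and let $n\to\infty$ to get
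$$
c_1h_0\leq CR^{-d/p}\|h-h_0\|_{L_p(B_R(x_0))}.
$$
This is impossible as $R\to0$. Exchanging $u_n$ and $u$ excludes $h(x_0)<0$. The theorem is proved. \qed

\begin{remark}\label{bmo}
The a priori $L_p$ estimates allow discontinuous dependence on $x$. Let $F(x,W)=\sup_{\mu\in\cA(x)}\mu(W)$ be measurable in $x$, with $\cA(x)\subset\cK$. Assume that for every ball $B$ there is an $x$-independent operator $F_B$ of the same type with
$$
\frac1{|B|}\int_B\sup_{\|W\|_X\leq1}|F(x,W)-F_B(W)|\,dx\leq\eta.
$$
Fix $q<q_1<p$. Applying \eqref{keyeq} to $F_{\delta^{-1}B}$ and using H\"older's inequality, we get
$$
w^\#\leq C\ep\,\bM_qw+C_\ep\,\bM_qF(\cdot,Au)+C_\ep\,\eta^{\frac1q-\frac1{q_1}}\,\bM_{q_1}\|Au\|_X.
$$
By Lemma \ref{lin}$(i)$, Theorem \ref{thmCZ}$(i)$ therefore holds when $\eta\leq\eta(d,\alpha,\Lambda,p)$. The proofs of Theorem \ref{thmCZ}$(ii)$ and of the a priori estimate \eqref{main} carry over unchanged.
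\end{remark}

\appendix

\section{Auxiliary results}

Put $\cN(k):=\sum_{n\leq d+1}\int\jb{x}^\kappa|D^nk|\,dx$. Since $W^d_1\subset L_\infty$,
\begin{equation}\label{Nk}
\big\|\jb{x}^\kappa(|k|+|Dk|)\big\|_{L_s}\leq C\cN(k),\qquad1\leq s\leq\infty.
\end{equation}

\begin{lemma}\label{ker}
Let $\mu\in\cK$, and let $p_t$ be the transition density of $L_\mu$. Then
$$
\cN(p_1)+\cN(A_ep_1)\leq C,\qquad\cN(A_ep_1-A_{e'}p_1)\leq C|e-e'|^\kappa.
$$
\end{lemma}

\begin{proof}
Separating the jumps of size at most $1$, we write $p_1=\varphi*\nu$. Here $\nu$ is a compound Poisson law with $\int(1+|x|)^\kappa d\nu\leq C$. Also $\hat\varphi=e^{-\Theta}$, where $\Theta\geq\Lambda^{-1}|\xi|^\alpha-C$ and $|D^n\Theta|\leq C_n\jb{\xi}$ for $n\geq1$. So $\varphi$ lies in a bounded subset of the Schwartz space, and it suffices to prove the bounds for $\varphi$.

Let $\delta_y\varphi:=\varphi(\cdot+y)+\varphi(\cdot-y)-2\varphi$. Then
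$$
\cN(\delta_{re}\varphi)\leq C(r^2\wedge r^\kappa),\qquad \cN(\delta_{re}\varphi-\delta_{re'}\varphi)\leq C|e-e'|^\kappa(r^2\wedge r^{2\kappa}).
$$
For $r\geq1$, the second bound follows from $1\wedge r|e-e'|\leq(r|e-e'|)^\kappa$. Since $2\kappa<\alpha<2$, we can integrate against $r^{-1-\alpha}dr$.
\end{proof}

\begin{lemma}\label{lin}
Let $\mu\in\cK$, $r\geq r_0$ and $u\in H^\alpha_r$, and let $B$ be a ball.
\begin{enumerate}[(i)]
\item $\|Au\|_{L_r(\bR^d;X)}\leq C\|L_\mu u\|_{L_r}$.
\item $\osc_r(Au;B)\leq C\cO_r(L_\mu u;B)$.
\item If $|L_\mu u|\leq1$ and $L_\mu u$ is constant on $KB$, $K\geq4$, then $\|Au(x)-Au(x')\|_X\leq CK^{-\kappa/4}$ for a.e.\ $x,x'\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k$ with $\int k=0$, put $k_s:=s^{-d}k(\cdot/s)$ and $T_ky:=\int_{1/n}^nk_s*y\,ds/s$. All bounds below are uniform in $n$. Since $|\hat k(\xi)|\leq C\cN(k)(|\xi|^\kappa\wedge|\xi|^{-1})$, the norm of $T_k$ on $L_2$ is at most $C\cN(k)$. Moreover,
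$$
\int_{|x|>2|z|}|k_s(x-z)-k_s(x)|\,dx\leq C\cN(k)\big((s/|z|)^\kappa\wedge(|z|/s)\big),
$$
which gives H\"ormander's condition. By the Calder\'on--Zygmund theorem \cite{Ste}, the norm of $T_k$ on $L_r$ is at most $C\cN(k)$.

For $k=k_e:=\alpha A_ep_1$, scaling shows that
$$
T_{k_e}(-L_\mu u)=\int_{n^{-\alpha}}^{n^\alpha}A_eP_t(-L_\mu u)\,dt=(P_{n^{-\alpha}}-P_{n^\alpha})A_eu\to A_eu.
$$
We apply the $L_r$ bound to $k_e$ and to $k_e-k_{e'}$, and use Lemma \ref{ker}. Minkowski's inequality in the definition of the norm of $X$ then shows that $y\mapsto(T_{k_e}y)_{e\in\bS}$ is bounded from $L_r$ to $L_r(\bR^d;X)$. This proves $(i)$.

For the rest, we may assume $B=B_1$. Put $y:=L_\mu u-(L_\mu u)_{B_1}$, and note that $T_k$ annihilates constants. The contribution of $y1_{B_4}$ is controlled by the bound just proved. For $y_2:=y1_{B_4^c}$ and $x,x'\in B_1$, H\"older's inequality and \eqref{Nk} give
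$$
|k_s*y_2(x)-k_s*y_2(x')|\leq C\cN(k)\big\|\jb{z}^{-\kappa/2}y_2\big\|_{L_r}\times
\begin{cases}s^{\kappa-d/r},&s\leq1,\\ s^{\kappa/2-1},&s\geq1.\end{cases}
$$
We integrate against $ds/s$, again for $k_e$ and $k_e-k_{e'}$. Thus the contribution of $y_2$ oscillates on $B_1$, in the norm of $X$, by at most $C\|\jb{z}^{-\kappa/2}y_2\|_{L_r}$. Now \eqref{tail} gives $(ii)$. In $(iii)$, $y=0$ on $B_K$ and $|y|\leq2$, so the last norm is at most $CK^{-\kappa/4}$.
\end{proof}

\begin{lemma}\label{bump}
There is $N=N(d,\alpha,\Lambda)\geq3$ such that $b(x)=(1-|x|^2)_+^N$ satisfies $M^-[b]\geq2b$ for $|x|\geq\varrho_0:=1/(8\sqrt d)$.
\end{lemma}

\begin{proof}
The claim is clear for $|x|\geq1$, so let $t:=1-|x|^2>0$. By the convexity of $\tau\mapsto\tau_+^N$,
$$
b(x+re)+b(x-re)-2b(x)\geq2(t-r^2)_+^N-2t^N\geq-2Nt^{N-1}(1\wedge r^2).
$$
Let $c_1^\alpha:=1/(2\Lambda^2)$. By \eqref{nondeg}, each $\mu\in\cK$ gives mass at least $1/(2\Lambda)$ to $\{e:|e\cdot x|\geq c_1|x|\}$. For such $e$ and $c_1\varrho_0/2\leq r\leq c_1\varrho_0$, one of the values $b(x\pm re)$ is at least
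$$
(t+c_2)^N\geq c_2(1+c_2)^{N-1}t^{N-1},\qquad c_2:=(c_1\varrho_0)^2/2.
$$
Hence $L_\mu b(x)\geq(c(1+c_2)^N-CN)t^{N-1}$. This is at least $2t^N$ for large $N$.
\end{proof}

The next lemma is a global form of a known barrier (cf.\ \cite{RSC1,DR}).

\begin{lemma}\label{bar}
Let $D$ be a bounded $C^1$ open set and $0<\beta<\alpha/2$. There is $\Psi_\beta\in C^\beta(\bR^d)\cap C^\infty(D)$, vanishing on $D^c$, such that in $D$
$$
\Psi_\beta\approx\rho^\beta,\qquad|D\Psi_\beta|\leq C\rho^{\beta-1},\qquad M^+[\Psi_\beta]\leq-c\rho^{\beta-\alpha}.
$$
\end{lemma}

\begin{proof}
Mollify $\rho$ with an even kernel at a scale which is a small multiple of a regularized distance, and extend the result by zero. This gives $\psi\approx\rho$ with $|D^k\psi|\leq C_k\rho^{1-k}$. Let $x_n\in D$ with $\rho(x_n)\to0$. Since $D$ is $C^1$, a subsequence of $\rho(x_n+\rho(x_n)y)/\rho(x_n)$ converges locally uniformly to $(1+y\cdot\nu)_+$ for a unit vector $\nu$. The mollification preserves affine functions. So $\psi(x_n+\rho(x_n)y)/\rho(x_n)$ has the same limit, locally uniformly and in $C^2(B_{1/2})$. These functions are bounded by $C\jb{y}$.

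In one dimension, $\Delta^{\alpha/2}t_+^\beta=-c_\beta t^{\beta-\alpha}$ for $t>0$, with $c_\beta>0$. Therefore $v:=\psi^\beta$ satisfies $\rho(x_n)^{\alpha-\beta}A_ev(x_n)\to-c_\beta|e\cdot\nu|^\alpha$ uniformly in $e$. By \eqref{nondeg}, there is $\rho_0>0$ such that $M^+[v]\leq-c\rho^{\beta-\alpha}$ where $0<\rho<\rho_0$. In the rest of $D$, $M^+[v]\leq C$.

Put $\Psi_\beta:=\Phi(v)$ with $\Phi(t):=t/(t+\ep)$. Since $\Phi$ is concave and $v=0$ on $D^c$,
$$
\Phi(v(z))-\Phi(v(y))\leq\Phi'(v(y))(v(z)-v(y))-\big(\Phi(v(y))-v(y)\Phi'(v(y))\big)1_{D^c}(z).
$$
Moreover $y\pm re\in D^c$ for $y\in D$ and $r>\operatorname{diam}D$. Hence $M^+[\Psi_\beta]\leq(\ep M^+[v]-cv^2)/(v+\ep)^2$ in $D$, and it suffices to take $\ep$ small.
\end{proof}

\begin{lemma}\label{com}
For $0<\gamma\leq\beta_1-\beta_0$, the commutator $\cC_eu=A_e(\zeta u)-\zeta A_eu$ satisfies
\begin{align*}
|\cC_eu(x)|&\leq C\jb{x}^{-1-\alpha}\big(\|u\|_{C^{\beta_0}(B_{7/8})}+\|u\|_*\big),\\
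\|\cC_eu\|_{C^\gamma(\bR^d)}&\leq C\big(\|u\|_{C^{\beta_0+\gamma}(B_{7/8})}+\|u\|_{*,\gamma}\big).
\end{align*}
\end{lemma}

\begin{proof}
We have
$$
\cC_eu(x)=c_\alpha\,\mathrm{p.v.}\int_\bR\big(\zeta(x+re)-\zeta(x)\big)u(x+re)\,|r|^{-1-\alpha}dr.
$$
The part $|r|>1/16$ is controlled by the tail norms. For $|x|\geq2$, only an interval of length at most $2$ with $|r|\geq|x|-1$ contributes, which gives the decay.

The part $|r|\leq1/16$ vanishes unless $x\in B_{13/16}$. There we write $u(x+re)=u(x)+(u(x+re)-u(x))$. The first term gives $u$ times a smooth function. The second is at most $|r|^{\beta_0}\|u\|_{C^{\beta_0}(B_{7/8})}$, and its $C^\gamma$ norm in $x$ is at most $C|r|^{\beta_0}\|u\|_{C^{\beta_0+\gamma}(B_{7/8})}$. Since the increment of $\zeta$ is $O(|r|)$ in $C^1$ and $1+\beta_0>\alpha$, the integrals converge.
\end{proof}

\end{document}
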